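\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\def\F{\mathcal{F}}
\def\R{\mathbb{R}}
\def\Crit{\mathrm{Crit}}
\def\dv{\operatorname{div}}
\def\pr{\mathrm{pr}}

\title{\textbf{A $C^0$ Version of Giroux's Theorem\\ for Surfaces in Contact 3--Manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which homeomorphisms between closed oriented surfaces in contact $3$--manifolds extend to contact homeomorphisms of neighbourhoods. They are exactly those that preserve the oriented characteristic foliation and the signs of its singular points. Nothing is assumed about the singular set or the dynamics. Necessity sharpens the rigidity theorem of Serraille and Stoki\'c and answers their question about orientations. Sufficiency is a converse to that theorem: the contact germ along a closed oriented surface has no further $C^0$ invariant.
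\end{abstract}

\tableofcontents

\section{Introduction}

Let $(Y,\xi=\ker\alpha)$ be a cooriented contact $3$--manifold, and let $\Sigma\subset Y$ be an oriented surface with area form $\Omega$. The equation
\[\iota_X\Omega=\alpha|_\Sigma\]
defines a vector field whose non-constant orbits are the leaves of the \emph{oriented characteristic foliation} $\F_\Sigma$. The zeros of $X$ form the singular set $\Crit(\F_\Sigma)$. At a zero the divergence of $X$ does not vanish, and its sign is the \emph{sign} of the singular point. Giroux \cite{Gi} proved that the smooth type of $\F_\Sigma$ is a complete invariant of the germ of $\xi$ along $\Sigma$. We prove the corresponding statement in $C^0$ contact geometry.

All contact embeddings in this paper preserve coorientations. A \emph{contact homeomorphism} is a homeomorphism between open subsets of contact manifolds that is a locally uniform limit of contact embeddings. Serraille and Stoki\'c \cite[Theorem 1]{SS} showed that if a contact homeomorphism of $Y$ takes $\Sigma$ to a smooth surface, then it takes singular points to singular points and leaves to leaves. They asked whether it can reverse the leaves \cite[Question 1]{SS}. They also showed that one finer invariant, the non-degeneracy of a closed leaf, can be lost \cite[Theorem 2]{SS}. Our main theorem says exactly what survives.

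We call an orientation-preserving homeomorphism $h:\Sigma\to\Sigma'$ a \emph{topological equivalence} if
\begin{enumerate}[label=(\roman*)]
\item it maps $\Crit(\F_\Sigma)$ onto $\Crit(\F_{\Sigma'})$, preserving signs;
\item it maps leaves onto leaves, preserving their orientations.
\end{enumerate}

\begin{thm}\label{main}
Let $\Sigma\subset(Y,\xi)$ and $\Sigma'\subset(Y',\xi')$ be closed oriented surfaces. An orientation-preserving homeomorphism $h:\Sigma\to\Sigma'$ extends to a contact homeomorphism between neighbourhoods if and only if it is a topological equivalence. Moreover:
\begin{itemize}
\item[-] The ``only if'' part also holds for surfaces that are not closed.
\item[-] The extension $\Phi:U\to U'$ can be chosen smooth off $\Sigma$, and equal to the uniform limit of contactomorphisms $\Phi_k:U\to U'$ that agree with $\Phi$ outside compact neighbourhoods shrinking to $\Sigma$.
\end{itemize}
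\end{thm}

\begin{proof}
Necessity is Proposition \ref{rigid}. The extension is constructed in Section \ref{ss.proof}.
\end{proof}

\noindent In particular, a limit of coorientation-preserving contactomorphisms never reverses the leaves. If the approximating maps reverse the coorientation, we apply the theorem with $-\alpha'$ in place of $\alpha'$ and find that all leaves and all signs are reversed. This answers the question of \cite{SS}. In the ambient setting of that paper, the converse takes the following form.

\begin{cor}\label{ambient}
Let $h:\Sigma\to\Sigma'$ be a topological equivalence of closed oriented surfaces. There are a homeomorphism $\phi:Y\to Y$, which is a uniform limit of contactomorphisms of $Y$, and a contact embedding $\iota$ of a neighbourhood of $\Sigma'$ into $Y$, such that $\phi|_\Sigma=\iota\circ h$. One can take $\phi$ arbitrarily close to the identity and supported arbitrarily close to $\Sigma$.
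\end{cor}

\begin{cor}\label{spheres}
An orientation-preserving homeomorphism between two embedded spheres in the standard contact $S^3$ extends to a contact homeomorphism of $S^3$ if and only if it is a topological equivalence.
\end{cor}

\noindent So every change of the characteristic foliation within its topological class is realized by a contact homeomorphism. The convex and non-convex tori of \cite{SS} are one example. For another, Denjoy's theorem shows that a torus whose foliation has no singular point and no closed leaf can be carried to a torus with a linear foliation, even if its holonomy is not smoothly linearizable. Likewise the eigenvalues of a saddle matter only through the sign of their sum.

Earlier work on submanifolds under contact homeomorphisms is mostly about rigidity. After the contact Eliashberg--Gromov theorem \cite{MS}, Legendrians were treated in \cite{DRS1,St,DRS2}. Coisotropic submanifolds were treated in \cite{Us} under bounds on the conformal factors, and in \cite{AIKL} for cosphere bundles. To our knowledge, the only earlier result in the direction of Corollary \ref{ambient} is \cite[Theorem 2]{SS}, which changes the holonomy of one closed leaf. We prove the converse only for closed oriented surfaces, and we do not address higher dimensions.

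Necessity is proved with the contact hammers of \cite{SS}, which derive from Opshtein's symplectic hammers \cite{Op}. We take the hammers non-negative and test them with a graph selector, which detects orientations and signs. The construction of the extension has three steps.
\begin{enumerate}
\item On the regular part we tilt both foliations slightly, and smooth $h$ to a conjugacy of the tilted foliations. Bowden and Massoni \cite{BM} proved a related smoothing theorem for foliations of $3$--manifolds. Here we also need the tilt to keep its sign.
\item We extend the conjugacy across the singular set by a form of Giroux flexibility. This gives closed surfaces on either side of $\Sigma$ and $\Sigma'$ with contactomorphic neighbourhoods.
\item We fill the region between two such surfaces. This is done explicitly over the regular part, and by Eliashberg's theorem on small balls elsewhere.
\end{enumerate}

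\section{Characteristic foliations on surfaces}

In this section we collect the local facts that we need. We orient $Y$ by $\alpha\wedge d\alpha$, so an oriented surface has a positive side. The Reeb field points to that side at positive singular points. Reversing the orientation of the surface reverses $X$ and exchanges the two sides and the two signs. We will often use this to treat only one side or one sign.

\begin{theorem}[Giroux \cite{Gi}; see also {\cite[\S2.5]{Ge}}]\label{giroux}
Let $g:S\to S'$ be a diffeomorphism of surfaces such that $g^*\alpha'$ is a positive multiple of $\alpha|_S$. Then $g$ extends to a contactomorphism of neighbourhoods. If an extension is already given near a compact subset of $S$, it can be kept near that subset.
\end{theorem}

\subsection{The singular set}

A positive singular point is either a hyperbolic source or has real eigenvalues $\lambda_1>0\ge\lambda_2$. The unstable and centre-stable manifold theorems \cite[Chapter 5]{Sh} give the following statement; compare \cite[Lemma 2.3]{SS}.

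\begin{lemma}\label{invariant}
At least two leaves converge to a positive singular point in backward time. The point has a neighbourhood in which all points whose forward orbits stay in that neighbourhood lie on a single compact $C^1$ arc.
\end{lemma}

A singular point is \emph{interior} if the singular set is a smooth curve near it. We write $\Crit_0$ for the closed set of all other singular points. Near a compact arc $\{x_2=0\}$ of interior points we have $X=x_2X_1$, where $X_1$ is transverse to the arc because $\dv X\ne0$. Straightening $X_1$ and applying Theorem \ref{giroux} gives the model
\begin{equation}\label{model}
\xi=\ker(dt-x_2\,dx_1),\qquad \Sigma=\{t=0\}.
\end{equation}
An interior point and initial segments of the two adjacent leaves form a smooth Legendrian arc, which we call a \emph{cut}.

\begin{lemma}\label{cuts}
Let $\Sigma$ be closed and $\delta>0$. There is a finite set $\mathcal P$ of interior singular points with the following property. The singular set has arbitrarily thin compact neighbourhoods $V\subset\Sigma$ which the cuts through $\mathcal P$ divide into discs of diameter less than $\delta$, each containing a singular point.
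\end{lemma}

\begin{proof}
The singular set lies in a smooth $1$--dimensional submanifold $\Gamma$ \cite[Proposition 2.1]{SS}. Cover a neighbourhood of it in $\Gamma$ by finitely many non-overlapping arcs of length less than $\delta/2$. Every interval in $\Gamma$ contains a regular point or an interior singular point, so we may assume that each endpoint is of one of these two kinds. Let $\mathcal P$ consist of the endpoints of the second kind. Remove from the arcs small intervals around the regular endpoints, as well as the parts far from the singular set. Then thicken what remains.
\end{proof}

\subsection{Two local modifications}

The first lemma is a form of the usual creation lemma.

\begin{lemma}\label{create}
Let $x$ be a point of a leaf $\ell$ of a surface $S$. There is an arbitrarily $C^0$--small isotopy of $S$, supported in an arbitrarily small flow box around $x$, after which $\ell$ is a union of leaves and singular points, and its last singular point is a hyperbolic source.
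\end{lemma}

\begin{proof}
By Theorem \ref{giroux} we may take $\alpha=dt+(1+q)\,dz$ with $|q|<1/2$, $S=\{t=0\}$ and $\ell=\{z=0\}$. Replace $S$ by the graph $t=-u(q)v(z)$. Here $u$ and $v$ have compact support, $v(z)=z$ near $0$, and $\sup|v|$ is small. Near $\ell$ the new characteristic field is $(1+q-u)\,\partial_q+u'z\,\partial_z$. Choose $u$ so that $1+q-u$ has a last zero, at which $u'=1/2$.
\end{proof}

\begin{lemma}\label{join}
Let $I\subset S$ be a compact arc of interior singular points. Suppose two leaves end at the two endpoints of $I$, arriving from opposite sides. There is an arbitrarily $C^0$--small isotopy of $S$, supported arbitrarily close to $I$, after which the two leaves are joined by a smooth Legendrian arc in $S$. All singular points near $I$ still have the sign of $I$.
\end{lemma}

\begin{proof}
In the model \eqref{model}, connect the leaves by a curve $x_1=m(x_2)$, $|x_2|\le\delta$, where $m$ is monotone and constant near $\pm\delta$, and $m'$ is even. Put
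\[F=\chi(x_1)\int_{-\delta}^{x_2}s\,m'(s)\,ds,\]
where $\chi$ is a cut-off equal to $1$ near $I$. Then $F$ has compact support, $|F|=O(\delta)$, and $dF=x_2\,dx_1$ along the curve. Replace $S$ by the graph $t=F$. This graph is transverse to $\partial_t$, so its singular points all have the same sign.
\end{proof}

\subsection{The regular part}\label{ss.regular}

Let $\Sigma^\circ=\Sigma\setminus\Crit(\F_\Sigma)$ and $\beta=\alpha|_\Sigma$. Choose a vector field $N$ on $\Sigma^\circ$ with $\beta(N)=1$, and let $(\gamma,\beta)$ be the coframe dual to $(X,N)$. We regard $(x,p)\in\Sigma^\circ\times\R$ as the oriented line spanned by $X-pN$ at $x$. The standard contact structure on the space of oriented lines is then $\ker(\beta+p\gamma)$.

By Theorem \ref{giroux}, a neighbourhood $W$ of $\Sigma^\circ$ in $Y$ is identified with a neighbourhood of $\{p=0\}$, and $\{p>0\}$ is the positive side. The projection $\pi:W\to\Sigma^\circ$ has Legendrian fibres. We take $W$ so thin that the diameters of the fibres tend to zero at the singular set, and that $\pi^{-1}(K)$ stays away from the singular set for every compact $K$.

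The graph $\Sigma_c=\{p=c(x)\}$ of a function $c$ has no singular points. Its characteristic foliation projects to the foliation $\F_c$ directed by $X_c=X-cN$. An orientation-preserving diffeomorphism $g$ of surfaces acts on oriented lines by a contactomorphism $\hat g$. If $g$ maps $\F_c$ to $\F'_{c'}$, then $\hat g$ maps $\Sigma_c$ to $\Sigma'_{c'}$.

\section{Extension theorems}

We use three standard results of Bennequin and Eliashberg \cite{El}; see also \cite[Chapter 4]{Ge}. They apply in particular inside Darboux balls, which are tight.
\begin{enumerate}[label=(E\arabic*)]
\item Two tight contact structures on a closed ball that agree near the boundary are isotopic relative to a neighbourhood of the boundary. Hence a contactomorphism between boundary collars of two tight balls extends over the balls, after shrinking the collars.
\item A Legendrian knot bounding a disc in a tight manifold satisfies $\mathrm{tb}+|\mathrm{rot}|\le-1$. In particular such a disc contains no closed leaf.
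\item Consider a disc with positively transverse boundary in a tight manifold. After a $C^0$--small isotopy fixed near the boundary, its singular points are non-degenerate and none is negative elliptic. The self-linking number of the boundary is then $-1-2h_-$, where $h_-$ counts the negative hyperbolic points.
\end{enumerate}

The next proposition is a version of Giroux's flexibility theorem \cite{Gi} that keeps track of where points go.

\begin{prop}\label{liouville}
Let $D\subset Y$ and $D'\subset Y'$ be compact oriented surfaces whose characteristic fields point outwards along the boundary and have only positive zeros. Let $f:D\to D'$ be an orientation-preserving diffeomorphism that preserves the foliations near $\partial D$. Suppose that finitely many disjoint properly embedded Legendrian arcs, possibly none, divide $D$ into discs. Suppose also that the images of these arcs are Legendrian, and that the discs and their images have tight neighbourhoods.

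Then there is an embedding $\tilde f:D\to Y'$, equal to $f$ near $\partial D$, such that $\tilde f^*\alpha'$ is a positive multiple of $\alpha|_D$. Its image is an arbitrarily $C^0$--small graph over $D'$, and each of the discs $P$ is mapped to the part over $f(P)$.
\end{prop}

\begin{proof}
The backward flow $\varphi^{-s}$ of $X$ preserves $D$ and each of the discs. There are no closed leaves by (E2). By the Poincar\'e--Bendixson theorem, every invariant probability measure is therefore carried by the singular set, where $\dv X>0$. It follows that for some $T>0$ the average $\frac1T\int_0^T\dv X\circ\varphi^{-s}\,ds$ is positive on $D$. Indeed, otherwise a limit of orbit averages would be an invariant measure against which $\dv X$ has non-positive integral. For
\[u=-\int_0^T(1-s/T)\,\dv X\circ\varphi^{-s}\,ds\]
this average equals $\dv X+Xu$. So the form $\beta_1=e^u\alpha|_D$ satisfies $d\beta_1>0$. The same argument applies to $D'$. Let $\beta_0$ be the pull-back under $f$ of the form obtained there.

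In flow coordinates near $\partial D$ we have $\beta_i=w_i(r,\theta)\,d\theta$ with $w_i>0$ and $\partial_rw_i>0$. Multiply $\beta_1$ by a small constant and interpolate monotonically in $r$. In this way we arrange that $\beta_1=\beta_0$ near $\partial D$.

Put $\beta_s=(1-s)\beta_0+s\beta_1$ and define $v_s$ by $\iota_{v_s}d\beta_s=\beta_0-\beta_1$. This field vanishes near $\partial D$. It is tangent to the arcs, because both forms vanish on them. Moser's argument gives a diffeomorphism $\psi$ that preserves each disc and satisfies
\[\psi^*\beta_0=\beta_1+d\sigma,\qquad \psi=\mathrm{Id}\text{ and }\sigma=0\text{ near }\partial D.\]
Let $\varphi_i^s$ be the Liouville flow of $\beta_i$ on the completion of $D$, and set $\psi_s=\varphi_0^{-s}\circ\psi\circ\varphi_1^s$ for $s>0$. This map also preserves each disc and is the identity near $\partial D$. The embedding
\[x\longmapsto\big(\psi_s(x),\,-e^{-s}\sigma(\varphi_1^s(x))\big)\in D\times\R\]
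pulls $dt+\beta_0$ back to $\beta_1$. By Theorem \ref{giroux}, $f$ extends to a contactomorphism from a neighbourhood of $D\times\{0\}$ onto a neighbourhood of $D'$. Take $s$ large.
\end{proof}

\begin{lemma}\label{disc}
Let $\Delta\subset Y$ and $\Delta'\subset Y'$ be discs with tight neighbourhoods, whose boundaries are positively transverse with self-linking number $-1$. Let $G$ be a contactomorphism, defined near $\partial\Delta$, that maps a collar of $\Delta$ onto a collar of $\Delta'$. After $C^0$--small isotopies of the discs, fixed near their boundaries, $G$ extends to a contactomorphism between neighbourhoods of the discs that maps $\Delta$ onto $\Delta'$.
\end{lemma}

\begin{proof}
By (E3) we may assume that both discs have only positive singular points. Apply Proposition \ref{liouville} with no arcs, and then Theorem \ref{giroux}.
\end{proof}

\section{$C^0$-Rigidity of Oriented Characteristic Foliations}

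In this section we prove the necessity in Theorem \ref{main}. The argument is local, and it also reproves \cite[Theorem 1]{SS}. We write $J^1\R=\{(q,z,u)\}$, with contact form $dz-u\,dq$.

\begin{lemma}\label{selector}
Let the homeomorphism $\theta$ of $J^1\R$ be a uniform limit of time-one maps of non-negative contact Hamiltonians supported in a fixed compact set. Let $L$ be the image of the zero section under $\theta$. There is a compactly supported Lipschitz function $F\ge0$ such that:
\begin{enumerate}[label=(\roman*)]
\item for every $q$, the set $L$ contains a point $(q,F(q),u)$;
\item if $u\ge a$ on the part of $L$ over an open interval, then $F'\ge a$ almost everywhere on that interval, and likewise for $u\le a$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\theta$ be one of the time-one maps. We may work in $J^1S^1$. By Chekanov's theorem \cite{Che}, the isotopy of the zero section has generating functions $S_t(q,\zeta)$ that are quadratic at infinity. Let $F$ be the graph selector \cite{Cha,PPS}, that is, the minimax value of $S_1(q,\cdot)$. It is Lipschitz, satisfies (i), and $(q,F(q),F'(q))\in L$ for almost every $q$. Since the isotopy is non-negative, $\partial_tS_t\ge0$ at the critical points of $S_t(q,\cdot)$. So the minimax value is non-decreasing in $t$, as in \cite[Lemma 5.2]{CN} and \cite{CFP}. Hence $F\ge0$.

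In general, the selectors of the approximating maps have uniformly bounded supports and Lipschitz constants. A subsequence converges uniformly, and the limit satisfies (i) and (ii).
\end{proof}

\begin{prop}\label{rigid}
Let $\phi$ be a contact homeomorphism defined near an oriented surface $\Sigma$. Suppose that $\Sigma'=\phi(\Sigma)$ is smooth, and orient it by $h=\phi|_\Sigma$. Then $h$ is a topological equivalence.
\end{prop}

\begin{proof}
Write $\phi=\lim\phi_k$. By degree theory $\phi$ preserves the ambient orientation, and hence the sides of the surfaces. Also $\phi_k^{-1}\to\phi^{-1}$ locally uniformly. Let $\psi^t$ be the flow of a non-negative Hamiltonian with small support. Then $\phi_k\psi^t\phi_k^{-1}$ is a non-negative isotopy. So Lemma \ref{selector} applies to $\theta^t=\phi\psi^t\phi^{-1}$ in any Darboux chart containing the image of the support. Note that $\theta^t\to\mathrm{Id}$ uniformly as $t\to0$.

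\medskip\noindent\emph{Step 1: regular points.} Suppose that $x$ and $h(x)$ are both regular. Near each of them choose a chart in $J^1\R$ in which the surface is $\{u=0\}$ and the leaves are directed by $\partial_q$. Then $\phi$ preserves the sign of $u$. We may assume that the plaque of $h(x)$ lies on the zero section. Let $y$ be a nearby point after $x$ on its plaque.

Take a Hamiltonian $f(q)k(z)\chi(u)$ with non-negative factors and $\chi=1$ near $0$. We ask that $k$ be positive exactly on a small interval around $z(x)$. We ask that $f'$ be positive exactly on a small interval around $q(x)$, and negative exactly on a small interval around $q(y)$. Near $\{u=0\}$ the flow is
\[\dot q=0,\qquad\dot z=fk,\qquad\dot u=f'k+ufk'.\]
For small $t>0$ it pushes a small open rectangle $B_1\ni x$ into $\{u>0\}$ and a small open rectangle $B_2\ni y$ into $\{u<0\}$. The rest of $\Sigma$ stays in $\Sigma$. Let $L$ and $F$ be given by Lemma \ref{selector} for $\theta^t$, with $t>0$ small.

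Suppose $h(y)$ is not on the zero section. For small rectangles we then have $L\subset\{u\ge0\}$, and $u$ has a positive lower bound over an interval around $q(h(x))$. So $F$ is non-decreasing and non-constant. This is impossible, since $F$ has compact support.

Suppose next that $q(h(y))<q(h(x))$, and choose $q_*$ between these values. For small rectangles and small $t$ we have $u\le0$ on the part of $L$ over $(-\infty,q_*)$, with a negative upper bound near $q(h(y))$. Thus $F(q_*)<0$, which is also impossible.

Therefore, near points that are regular for both surfaces, $h$ maps oriented plaques to oriented plaques. The same then holds for $h^{-1}$.

\medskip\noindent\emph{Step 2: singular points.} Suppose that $x$ is singular, say positive, and that $h(x)$ is regular. Two leaves converge to $x$ in backward time. By Step 1 their ends are mapped to two disjoint leaf segments that converge to $h(x)$ in backward time. This cannot happen in a flow box. The same argument applies to $h^{-1}$.

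\medskip\noindent\emph{Step 3: signs.} Suppose that $x$ is positive and $h(x)$ is negative. Leaves converge to $h(x)$ in backward time, so $h(x)$ is not a sink. Choose Darboux coordinates centred at $h(x)$ with contact form $dz+\frac12(q\,du-u\,dq)$, and write $\Sigma'=\{z=\Xi(q,u)\}$. Up to a positive factor, the eigenvalues at $h(x)$ are $-\frac12\pm\sqrt{-\det\operatorname{Hess}\Xi}$. Hence the Hessian is indefinite. After a linear area-preserving change of $(q,u)$,
\[\Xi(q,0)\ge0\ge\Xi(0,u)\quad\text{near the origin.}\]
Since $h(x)$ is negative, the positive side is $\{z<\Xi\}$. Thus the $q$--axis lies in the closed positive side near the origin. Replacing $z$ by $z+qu/2$ identifies the chart with part of $J^1\R$. This makes the $q$--axis the zero section and does not change $z$ on $\{q=0\}$.

Take a non-negative Hamiltonian equal to $1$ near $x$. For small $t>0$ its flow maps the closed positive side near $x$ into the open positive side. So every point of $L$ with $q=0$ has $z<\Xi(0,u)\le0$. This contradicts $F(0)\ge0$.
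\end{proof}

\section{$C^0$-Flexibility of Topological Equivalences}

In this section we construct the extension. Section \ref{ss.setup} states two propositions, and Section \ref{ss.proof} deduces the results of the introduction from them. The remaining subsections prove the propositions.

\subsection{Setup}\label{ss.setup}

Fix a topological equivalence $h:\Sigma\to\Sigma'$ of closed surfaces, which we may assume connected. Fix Riemannian metrics, tubular neighbourhoods, and the data of Section \ref{ss.regular} for both surfaces. Primes denote objects attached to $\Sigma'$, and $\pr$ is the tubular projection to $\Sigma$. We abbreviate $\Crit(\F_\Sigma)$ to $\Crit$. Both singular sets lie locally in smooth curves, so $h$ preserves interior singular points. Put
\[K_\delta=\{x\in\Sigma: d(x,\Crit)\ge\delta\},\qquad L_\delta=\{x\in\Sigma: d(x,\Crit_0)\ge\delta\}.\]

\begin{defn}
A \emph{$\delta$--slice} consists of an embedding $j:\Sigma\to Y\setminus\Sigma$ and a contact embedding $G$ of a neighbourhood of $S=j(\Sigma)$ into $Y'\setminus\Sigma'$, with the following properties.
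\begin{enumerate}[label=(S\arabic*)]
\item The surfaces $S$ and $S'=G(S)$ lie on sides of the same sign, called the sign of the slice. The map $j$ is $\delta$--close to the inclusion, and $G\circ j$ is $\delta$--close to $h$.
\item There are smooth functions $c$ on $\Sigma^\circ$ and $c'$ on $\Sigma'^\circ$, of that sign, with $0<|c|,|c'|<\delta$. There is also an orientation-preserving diffeomorphism $g:\Sigma^\circ\to\Sigma'^\circ$ that is $\delta$--close to $h$ and maps $\F_c$ to $\F'_{c'}$. For $x\in K_\delta$ we have $j(x)=(x,c(x))$, and $G=\hat g$ near $j(x)$. Moreover $S=\Sigma_c$ in $\pi^{-1}(K_\delta)$, and $S'=\Sigma'_{c'}$ in $\pi'^{-1}(h(K_\delta))$.
\item For $x\in K_\delta$, one can go from $h(x)$ to $g(x)$ along a segment of $\F_{\Sigma'}$ followed by a segment of $\F'_{c'}$, each of length less than $\delta$.
\item On $L_\delta$, the map $j$ is $\delta$--close to the inclusion in the $C^2$ sense, and it maps singular points to singular points.
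\end{enumerate}
\end{defn}

For small $\delta$ the surface $S$ is homologous to $\Sigma$ in the tubular neighbourhood, so it separates that neighbourhood. The same holds for $S'$. Since $G$ preserves orientation, it maps the side of $S$ facing $\Sigma$ to the side of $S'$ facing $\Sigma'$.

\begin{prop}\label{exist}
For every $\delta>0$ there are $\delta$--slices of both signs.
\end{prop}

\begin{prop}\label{fill}
For every $\varepsilon>0$ there is $\delta_0>0$ with the following property. For each $\delta_0$--slice $(j_0,G_0)$ there is $\delta_1>0$ such that, for every $\delta_1$--slice $(j_1,G_1)$ of either sign, the germs of $G_0$ and $G_1$ extend to a contactomorphism $\Phi:M\to M'$ with
\[d\big(\Phi(y),h(\pr\,y)\big)<\varepsilon\qquad(y\in M).\]
Here $M$ is the compact region between $S_0$ and $S_1$, and $M'$ is the one between $S_0'$ and $S_1'$.
\end{prop}

\subsection{Proof of Theorem \ref{main} and its corollaries}\label{ss.proof}

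Inductively choose slices $(j_k,G_k)$ of sign $(-1)^k$, for $k\ge0$, converging to $\Sigma$ and $\Sigma'$. We choose each one much closer to these surfaces than its predecessors. By Propositions \ref{exist} and \ref{fill}, we can arrange that for $l=k+1$ and $l=k+2$ the germs of $G_k$ and $G_l$ extend to a contactomorphism
\[\Phi_{k,l}:M_{k,l}\to M'_{k,l}\]
of the regions between the slices, which is $2^{-k}$--close to $h\circ\pr$.

Let $U$ and $U'$ be the interiors of $M_{0,1}$ and $M'_{0,1}$. The regions $M_{k,k+2}$ tile $M_{0,1}\setminus\Sigma$, and the maps $\Phi_{k,k+2}$ have the same germs along common boundaries. They therefore define a contactomorphism $\Phi:M_{0,1}\setminus\Sigma\to M'_{0,1}\setminus\Sigma'$. Extend it by $h$. The estimate shows that the result is continuous. As a continuous bijection of compact spaces, it is a homeomorphism.

Let $\Phi_k$ equal $\Phi_{k,k+1}$ on $M_{k,k+1}$ and $\Phi$ elsewhere. This is a contactomorphism $U\to U'$ within $2^{1-k}$ of $\Phi$. This proves Theorem \ref{main}.

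For Corollary \ref{ambient}, take $k$ large, $\iota=\Phi_k^{-1}$ and $\phi=\Phi_k^{-1}\circ\Phi$, extended by the identity. Then $\phi$ is supported in $M_{k,k+1}$ and is the limit of $\Phi_k^{-1}\circ\Phi_m$ as $m\to\infty$. It tends to the identity as $k\to\infty$. For Corollary \ref{spheres}, the complements of $U$ and $U'$ each consist of two tight balls. Extend $\Phi$ over them by (E1), and use the same extension for all $\Phi_k$. \qed

\subsection{Smoothing on the regular part}

The image under $h$ of a leaf of $\F_c$ can be very irregular. For small $c$, however, it is nearly tangent to $\F_{\Sigma'}$ on a large scale. We smooth these curves by sliding them along $\F_{\Sigma'}$.

\begin{lemma}\label{smooth}
Let $\eta$ be a positive continuous function on $\Sigma'^\circ$. There is a positive continuous function $\eta_0$ on $\Sigma^\circ$ with the following property. For every smooth $0<c<\eta_0$ there are a smooth $0<c'<\eta$ and an orientation-preserving diffeomorphism $g:\Sigma^\circ\to\Sigma'^\circ$ mapping $\F_c$ to $\F'_{c'}$. One can go from $h(x)$ to $g(x)$ along a segment of $\F_{\Sigma'}$ followed by a segment of $\F'_{c'}$, each shorter than $\eta(h(x))$.
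\end{lemma}

\begin{proof}
\emph{Step 1: local smoothing.} Choose a locally finite cover of $\Sigma'^\circ$ by relatively compact open sets $O_i$, and a subordinate partition of unity $\chi_i$. We may assume that a compact neighbourhood $O_i^+$ of $\overline{O_i}$ lies in a flow box with coordinates $(Q,Z)$, where $X'=\partial_Q$ and $N'Z>0$. We may also assume that the preimage of this box is relatively compact in a flow box with coordinates $(q,z)$, where $X=\partial_q$ and $Nz>0$, and that these boxes are locally finite. Then
\[h^{-1}(Q,Z)=\big(q(Q,Z),z(Z)\big),\]
with $q$ strictly increasing in $Q$ and $z$ strictly increasing in $Z$.

For $c>0$ small on the source box, let $b$ be the height at which a leaf of $\F_c$ meets $\{q=0\}$. Then $\partial_qb>0$ and $\partial_zb>0$, and $b\to z$ uniformly as $\sup c\to0$. Put $B=b\circ h^{-1}$.

Let $\varepsilon_i,a_i>0$ be small. We claim that, if $c$ is small enough on the box, there is a smooth function $\tilde B$ on $O_i^+$ with
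\begin{equation}\label{local}
0<\partial_Q\tilde B\le a_i\,\partial_Z\tilde B,\qquad B(Q-\varepsilon_i,Z)<\tilde B(Q,Z)<B(Q+\varepsilon_i,Z).
\end{equation}
By uniform continuity, choose $r>0$ such that $q(Q+s,Z-a_is)<q(Q+\varepsilon_i,Z)$ near $O_i^+$ for $0\le s\le2r$. For $r\le s\le2r$ the difference $z(Z)-z(Z-a_is)$ has a positive lower bound. Hence $B(Q+s,Z-a_is)<B(Q,Z)$ for these $s$, once $c$ is small. Therefore
\[B^*(Q,Z):=\max_{0\le s\le r}B(Q+s,Z-a_is)=\max_{0\le s\le2r}B(Q+s,Z-a_is).\]
The equality shows that $B^*$ is non-increasing in the direction $(1,-a_i)$. It is also continuous and strictly increasing in $Q$, and $B(Q,Z)\le B^*(Q,Z)<B(Q+\varepsilon_i,Z)$. A fine mollification of $B^*$ satisfies \eqref{local}.

\medskip\noindent\emph{Step 2: patching.} Let $\varphi^s$ be the flow of $X'$, and let $\rho\le1$ be a small positive continuous function on $\Sigma'^\circ$. Consider
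\[\mathcal D=\{(y,s):y\in\Sigma'^\circ,\ |s|<\rho(y)\}.\]
We think of $(y,s)$ as the point $y$ together with the plaque of $\F_c$ through $h^{-1}(\varphi^{-s}y)$. Over $O_i$ we use the coordinates $(y,b)$, where $b=B(Q-s,Z)$. The coordinate changes have the form $(y,b)\mapsto(y,\tau(b))$ with $\tau'>0$, so they define a smooth structure on $\mathcal D$. We lift $X'$ and $N'$ to $\mathcal D$ by keeping $b$ fixed.

Over $O_i$, define a smooth function $E_i$ by $\tilde B(Q-E_i,Z)=b$. By \eqref{local},
\[|E_i-s|<\varepsilon_i,\qquad X'E_i=1,\qquad\partial_bE_i<0,\qquad\partial_ZE_i\ge1/a_i.\]
Choose $a_i$ so that the last inequality implies $N'E_i>3/\eta$. Put $E=\sum\chi_i(y)E_i$. Then
\[dE=\sum\chi_i\,dE_i+\sum(E_i-s)\,d\chi_i.\]
So we can choose the $\varepsilon_i$, independently of $c$, such that
\[|E-s|<\rho/2,\qquad\tfrac12<X'E<2,\qquad N'E>2/\eta,\qquad\partial_bE<0.\]
Step 1 now imposes a locally finite family of upper bounds on $c$, and these define $\eta_0$.

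For each $y$, the function $E(y,\cdot)$ has exactly one zero $s(y)$. By the implicit function theorem, the value $B'(y)$ of $b$ at this zero is smooth in $y$. It satisfies $X'B'>0$ and $X'B'=c'N'B'$, where $c'=X'E/N'E$ lies in $(0,\eta)$. So $B'$ is a local first integral of $\F'_{c'}$.

The map $\kappa(y)=\varphi^{-s(y)}y$ satisfies $B\circ\kappa=B'$. It is therefore strictly increasing along each leaf of $\F_{\Sigma'}$. It moves points by a bounded flow time, so it is a homeomorphism. The homeomorphism $h_1=\kappa^{-1}\circ h$ satisfies $B'\circ h_1=b$, and hence maps $\F_c$ to $\F'_{c'}$. For small $\rho$, it differs from $h$ by an arbitrarily short slide along $\F_{\Sigma'}$.

\medskip\noindent\emph{Step 3: smoothing along the leaves.} Use flow boxes for $X_c$ and $X'_{c'}$ with transverse coordinates $b$ and $B'$. In them $h_1(q,b)=(k(q,b),b)$, where $k$ is continuous and strictly increasing in $q$. Mollify $k$ to get local functions $k_i$ with $\partial_qk_i>0$.

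The pairs $(x,y)$ with $y$ near $h_1(x)$ on the same plaque form a smooth $3$--manifold. On it the local functions $Q(y)-k_i(x)$ approximate the flow time from $h_1(x)$ to $y$. Patch them with a partition of unity in $y$, as in Step 2. If the mollifications are fine enough, the result has positive derivative along the leaves in $y$ and negative derivative along the leaves in $x$. Its zero set is the graph of a smooth map $g$ with $B'\circ g=b$ and positive derivative along the leaves. This map differs from $h_1$ by an arbitrarily short increasing slide along $\F'_{c'}$, so it is the required diffeomorphism.
\end{proof}

\subsection{Proof of Proposition \ref{exist}}

We construct a positive slice.

\medskip\noindent\emph{Step 1: two graphs.} Apply Lemma \ref{smooth} with $\eta$ very small and decaying fast at $\Crit'$. Then the conditions on $c'$ and $g$ in (S1)--(S3) hold with room to spare, $\Sigma'_{c'}$ lies in $W'$, and $g$ extends by $h$ to a homeomorphism $\Sigma\to\Sigma'$. We also arrange that the angle between $\F'_{c'}$ and $\F_{\Sigma'}$ tends to zero at $\Crit'$. We take $c$ so small, together with its derivatives, that
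\[T=\Sigma_c\cup\Crit\]
is a smooth surface, $C^2$--close to $\Sigma$ and tangent to it to infinite order along $\Crit$. It has the same singular points as $\Sigma$, with the same signs. The set $T'=\Sigma'_{c'}\cup\Crit'$ is a topological surface. The contactomorphism $\hat g$ is defined near $T\setminus\Crit$ and maps it to $T'\setminus\Crit'$.

Take contact Hamiltonians on $Y$ and $Y'$ that are supported very close to the singular sets and equal $\pm1$ near the singular points of sign $\pm$. Let $\Theta$ and $\Theta'$ be their flows for a small positive time. The compact sets $\Theta(T)$ and $\Theta'(T')$ lie in the open positive sides. The same is true of $\Theta(\mathcal N)$ and $\Theta'(\mathcal N')$ for small neighbourhoods $\mathcal N\supset T$ and $\mathcal N'\supset T'$.

We will modify $T$ inside $\mathcal N$ and $T'$ inside $\mathcal N'$ so that they have smoothly conjugate characteristic foliations. All modifications take place arbitrarily close to the singular sets, and those of $T$ take place arbitrarily close to $\Crit_0$. We describe them near the set $C$ of positive singular points. The negative points are treated in the same way.

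\medskip\noindent\emph{Step 2: a domain with outward boundary.} Apply Lemma \ref{cuts} to $T$, and let $V$ be the union of the discs that meet $C$. We take these discs so small that they and their images are much smaller than $\delta$, and that each lies in one of the neighbourhoods of Lemma \ref{invariant}.

Let $A$ be the compact set of points whose forward orbits stay in $V$. The cuts are invariant, so such a forward orbit stays in one disc $P$. It therefore lies on the $C^1$ arc $\Gamma_P$ given by Lemma \ref{invariant}. If it is not constant, it converges monotonically along $\Gamma_P$ to a singular point. This point lies in $\Crit_0$, since positive interior points attract no leaf.

Only finitely many leaves $\ell_1,\dots,\ell_m$ meet both $A$ and $\partial V$. Indeed, they contain disjoint subarcs of the finitely many $\Gamma_P$, each of length at least $d(\partial V,C)$. Every other leaf that meets $A$ lies in the interior of $V$. Near a regular point of $A\setminus\partial V$, the set $A$ is a single leaf segment, because it is contained in an arc.

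Apply Lemma \ref{create} to each $\ell_i$, close to its limit point, in a flow box that meets $A$ in just one segment. Make the changes so small that they stay in $\mathcal N$ and in the domain of $\hat g$, and that their images stay in $\mathcal N'$. Call the new surface $\tilde T$, and let $e_i$ be the last source on $\ell_i$. Let $\mathcal R$ be obtained from $A$ by deleting the part of each $\ell_i$ before $e_i$. This is a compact invariant subset of $\tilde T$, contained in the interior of $V$.

Consider a forward orbit that stays in a sufficiently thin neighbourhood of $\mathcal R$ and is not one of the $e_i$. It eventually leaves the flow boxes for good, since this neighbourhood meets the boundary of each box only where the flow exits. It is then an orbit in $A$, so it eventually lies in $\mathcal R$. By invariance it lies in $\mathcal R$ from the start.

A compact invariant set with this property is asymptotically stable for the reversed flow \cite[\S II.5]{Co}. By Wilson's theorem on Lyapunov functions \cite{Wi}, it has arbitrarily thin compact neighbourhoods $D$ with smooth boundary, along which the flow points outwards, and in which all backward orbits tend to $\mathcal R$. Fix such a $D\subset V$ whose only singular points are those of $C$ and the $e_i$.

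The cuts divide $D$ into small pieces. The backward flow deforms each piece into an arbitrarily small neighbourhood of a compact subset of an arc. So the pieces are simply connected, and hence are discs.

\medskip\noindent\emph{Step 3: the target.} Insert in $T'$ the images under $\hat g$ of the modified flow boxes. Let $D'$ be the part of the resulting surface that corresponds to $D$. Next replace $c'$ by $\chi c'$, where $0\le\chi\le1$ vanishes near $h(C)$ and equals $1$ outside a very thin neighbourhood of $h(C)$ in the interior of $D'$. Now $D'$ is smooth, and its characteristic field points outwards along $\partial D'$. Its singular points are those of $h(C)$ and the $\hat g(e_i)$. They are all positive, because $h$ preserves signs.

Let $a\in\mathcal P\cap C$. The images of the two halves of the cut through $a$ approach the singular arc through $h(a)$ from opposite sides. In the region where $\chi<1$, the new foliation is nearly parallel to $\F_{\Sigma'}$. So the continuations of the two halves end on that arc, very close to $h(a)$. Join them by Lemma \ref{join}.

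The resulting Legendrian arcs differ from the images of the cuts only in small discs around the points $h(a)$. They therefore divide $D'$ into small discs in the same pattern. So there is a diffeomorphism $f:D\to D'$ that agrees with $\hat g$ near $\partial D$, maps the cuts to these arcs, and maps each piece close to its image under $h$. All pieces lie in Darboux balls.

Apply Proposition \ref{liouville}, with the graph over $D'$ small enough to lie in $\mathcal N'$, and do the same at the negative points. Together with $\hat g$, this gives an embedding $\tilde T\to\mathcal N'$ that is close to $h$ and pulls $\alpha'$ back to a positive multiple of $\alpha|_{\tilde T}$. By Theorem \ref{giroux} it extends to a contact embedding $\tilde G$ of a neighbourhood, equal to $\hat g$ near the part over $K_\delta$.

Let $j$ be the natural parametrization of $\tilde T$ followed by $\Theta$, and let $G=\Theta'\circ\tilde G\circ\Theta^{-1}$. Properties (S1)--(S3) hold by construction. Property (S4) holds because $T$ was changed only near $\Crit_0$, and $\Theta$ is a $C^2$--small contactomorphism. \qed

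\subsection{Proof of Proposition \ref{fill}}

We make the following choices in order. Each is small in terms of the previous ones and of the moduli of continuity of $h$ and $h^{-1}$.
\begin{itemize}
\item A set $\mathcal P$ as in Lemma \ref{cuts}, for a diameter much smaller than $\varepsilon$.
\item Disjoint boxes $O_a\subset\Sigma$ around the points $a\in\mathcal P$, away from $\Crit_0$, with the coordinates $(x_1,x_2)$ of \eqref{model}.
\item A number $\rho>0$ and a neighbourhood $V$ as in Lemma \ref{cuts}, with $V\cap O_a=\{|x_2|\le\rho\}$. Let $K$ be the closure of $\Sigma\setminus V$, and let $K^+\subset\Sigma^\circ$ be a compact neighbourhood of $K$.
\item The number $\delta_0$ and the first slice, and then the number $\delta_1$ and the second slice.
\end{itemize}
Let $c_i,c_i',g_i$ be the data of the two slices. The slices are disjoint. Over $K^+$ and a neighbourhood of $h(K^+)$, the differences $c_0-c_1$ and $c_0'-c_1'$ both have the sign of the first slice. Let $M_K\subset M$ be the region between the graphs of $c_0$ and $c_1$ over $K$.

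\medskip\noindent\emph{Step 1: extension over $M_K$.} Let $x\in K^+$. By (S3), the plaque of $\F'_{c_0'}$ through $g_0(x)$ crosses the plaque of $\F_{\Sigma'}$ through $h(x)$ transversally, within $\delta_0$ of both points. As $\delta_1\to0$, the plaque of $\F'_{c_1'}$ through $g_1(x)$ converges to the latter plaque, uniformly in $x$. So it also crosses the first plaque. Call the crossing point $g(x)$. It is unique in a flow box, because the slopes of the two foliations are strictly ordered.

Take local first integrals of $\F_{c_0}$ and $\F_{c_1}$ as coordinates in the source. In the target take their transports by $g_0$ and $g_1$. In these coordinates $g$ is the identity. So $g$ is a local diffeomorphism mapping $\F_{c_i}$ to $\F'_{c_i'}$ for both $i$. It preserves orientation, because $c_0-c_1$ and $c_0'-c_1'$ have the same sign. Hence $\hat g$ maps the region between the graphs of $c_0$ and $c_1$ to the region between the graphs of $c_0'$ and $c_1'$.

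It remains to match $\hat g$ with $\hat g_i$ along the slices. Write $g=g_i\circ\kappa_i$. Then $\kappa_i(x)=\varphi_i^{\theta_i(x)}(x)$, where $\varphi_i$ is the flow of $X_{c_i}$ and $\theta_i$ is smooth. Since $g_i^{-1}$ is close to $h^{-1}$, we have $\sup|\theta_i|\to0$ as $\delta_0\to0$. Since $\kappa_i$ preserves orientation, $1+X_{c_i}\theta_i>0$. Thus the maps $x\mapsto\varphi_i^{s\theta_i(x)}(x)$, for $s\in[0,1]$, are strictly increasing along the leaves. They form an isotopy of embeddings of a neighbourhood of $K$. In particular $g$ is injective there.

This isotopy is generated by $v_sX_{c_i}$ for functions $v_s$ with $|v_s|\le\sup|\theta_i|$. Its lift to oriented lines has contact Hamiltonian $v_s\cdot(p-c_i)$. Cut off $v_s$ inside $K^+$, away from $K$, and replace the Hamiltonian by
\[H_s=v_s\cdot\mu(p-c_i).\]
Here $\mu$ has very small support, $\mu(r)=r$ near $0$, and $|\mu'|\le1$. The contact vector field of $H_s$ projects to
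\[\partial_pH_s\,X+(H_s-p\,\partial_pH_s)\,N,\]
which has size $O(\sup|\theta_i|)$. Let $\Theta_i$ be its time-one map. It preserves the graph of $c_i$, is supported very close to that graph, and moves base points only slightly. It equals $\hat\kappa_i$ near the part of the graph over $K$. Define
\[\Phi=\hat g\circ\Theta_0^{-1}\circ\Theta_1^{-1}\quad\text{near }M_K.\]
This map agrees with $\hat g_i=G_i$ along $S_i$ and is close to $h\circ\pr$. By (S2), $\Phi$ and the $G_i$ together give a contact embedding of a neighbourhood of $S_0\cup S_1\cup M_K$.

\medskip\noindent\emph{Step 2: cutting along singular arcs.} Let $R$ and $R'$ be the closures of $M\setminus M_K$ and $M'\setminus\Phi(M_K)$. So far $\Phi$ maps a collar of $\partial R$ onto a collar of $\partial R'$. If $\Crit$ contains long arcs, the components of $R$ are not small. We therefore extend $\Phi$ over a cross-section of $R$ near each $a\in\mathcal P$.

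Over $O_a$, the boundary of $R$ is an annulus with four faces. Two faces lie in the slices. By (S4), $j_i^*\alpha$ vanishes along $\{x_2=0\}$, and $j_i^*\alpha/x_2$ is $C^0$--close to a non-vanishing multiple of $dx_1$. So each of these faces has one singular arc, and its leaves are nearly parallel to the $x_2$--axis. The other two faces lie over $\{x_2=\pm\rho\}$ and are foliated by fibres of $\pi$. The four edges are transverse to $\xi$.

Push the first two faces slightly into $R$ by the Reeb flow, decrease $\rho$ slightly, and round the edges. Rounding a transverse edge creates no singular point. We obtain a smooth annulus $\mathcal A$ inside the collar, parallel to $\partial R$. It has exactly two singular arcs, of opposite signs, and its leaves run from one arc to the other with $x_1$ nearly constant.

Take the two leaves that leave a positive singular point close to $a$, and join their ends by Lemma \ref{join}. This gives a Legendrian core circle $\Lambda$ of $\mathcal A$, close to $a$, which contains exactly one positive singular point. The angle between the cooriented planes $\xi$ and $T\mathcal A$ along $\Lambda$ vanishes just once. Hence the twisting of $\xi$ relative to $\mathcal A$ along $\Lambda$ is $0$ or $\pm1$.

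Let $\Lambda_0\subset\partial R$ be a nearby parallel circle. We claim that $\Phi(\Lambda_0)$ bounds a disc in $R'$ close to $h(a)$. Push this circle slightly into $R'$ and contract it in $Y'$, close to $h(a)$. Make the contraction transverse to $S_0'\cup S_1'$. It crosses these surfaces along small loops. Such loops contract in small subsets of $S_0'\cup S_1'$, because both surfaces are parametrized by maps close to the homeomorphism $h$. Cutting and pasting therefore gives a small contraction in $M'$. The part of it that lies in $\Phi(M_K)$ comes from the box $O_a$, so it can be retracted to the images of the side faces. Dehn's lemma now gives the disc. In the same way $\Lambda_0$ bounds a disc in $R$ close to $a$. The discs for different points of $\mathcal P$ are disjoint.

We may assume that the first disc meets the collar in the image under $\Phi$ of the collar of the second, and that the latter collar crosses $\mathcal A$ transversally along $\Lambda$. Both discs lie in Darboux balls. The Thurston--Bennequin numbers of $\Lambda$ and $\Phi(\Lambda)$ equal the twisting number above. By (E2), both knots therefore have $\mathrm{tb}=-1$ and $\mathrm{rot}=0$. So the positive transverse push-off $\Lambda^+$ and its image both have self-linking number $-1$.

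Isotope the disc in $R$ near $\Lambda$ so that it contains $\Lambda^+$, and transport this isotopy by $\Phi$. Apply Lemma \ref{disc} to the subdiscs bounded by $\Lambda^+$ and $\Phi(\Lambda^+)$. This extends $\Phi$ over a neighbourhood of a small properly embedded disc $\Delta_a\subset R$, and $\Phi(\Delta_a)$ is a small properly embedded disc in $R'$.

\medskip\noindent\emph{Step 3: filling the balls.} Now $\Phi$ is a contact embedding of a neighbourhood of the connected set
\[\mathcal C=S_0\cup S_1\cup M_K\cup\bigcup_{a\in\mathcal P}\Delta_a.\]
Let $P$ be one of the discs into which the cuts divide $V$. The corresponding part of $\partial R$, together with the adjacent discs $\Delta_a$, is a sphere close to $P$. Its image is a sphere close to $h(P)$. By Alexander's theorem, both spheres bound small balls inside Darboux balls.

Along $S_0$, the outside of $M$ is adjacent to the first sphere and connects it to distant points. So the small ball lies on the other side, and its interior is a component of $M\setminus\mathcal C$. The same reasoning applies in $M'$, so $\Phi$ maps an inner collar to an inner collar. Round the corners inside the domain of $\Phi$, and extend $\Phi$ over each ball by (E1).

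We obtain a local contactomorphism $\Phi:M\to M'$ that restricts to a diffeomorphism of the boundaries. It is a covering of degree one, hence a contactomorphism. On $M_K$ it is $\varepsilon$--close to $h\circ\pr$ by Step 1. On the balls the same estimate holds because each ball is close to a small disc $P$ and its image is close to $h(P)$. \qed

\end{document}
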